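\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[small]{titlesec}
\titleformat{\section}{\large\sc}{\thesection.}{1em}{}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}

\title{\sc Thomas's Conjecture and Structures of Exponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thomas conjectured that a countable homogeneous structure in a finite relational language has only finitely many reducts. We prove this for all monadically NIP structures, and hence for all structures with at most exponentially many orbits on $n$-element sets. The best previous result of this kind applies to growth below $2^n$. We also show that every $\omega$-categorical monadically NIP structure is interdefinable with a finitely bounded homogeneous structure. The proof adapts the separation argument that links letter graphs to geometric grid classes.
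\end{abstract}

\section{Introduction}

Model theory and the study of infinite permutation groups often describe the same objects. A countable $\omega$-categorical structure is determined, up to interdefinability, by its automorphism group, and its reducts correspond to the closed groups containing that group. In 1991, Thomas~\cite{thomas} conjectured that there are only finitely many of these whenever the structure is homogeneous in a finite relational language.

Much of the evidence for this conjecture comes from listing the reducts of one structure at a time. This has been done for the rational order~\cite{cameron}, the rational order with a constant~\cite{jz}, the random graph~\cite{thomas}, and two tree-like structures~\cite{bbpp,bjp}, among others. Fewer results cover whole classes. Simon~\cite{simon:rank} settled the primitive NIP structures of thorn rank one, and Bodor~\cite{bodor:stable} the monadically stable ones.

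The work closest to ours concerns the number $f_n$ of orbits of the automorphism group on $n$-element sets. Building on Simon~\cite{simon:few}, Bodor~\cite{bodor:growth} classified the structures for which there is no polynomial $p$ with $f_n\ge 2^n/p(n)$. He deduced that they have finitely many reducts and are interdefinable with finitely bounded homogeneous structures. This hypothesis already excludes the rationals with two dense colours. We prove both conclusions for a much larger class.

\begin{theorem}
\label{thm-main}
A countable $\omega$-categorical monadically NIP structure has only finitely many reducts up to interdefinability. Each of them, including the structure itself, is interdefinable with a finitely bounded homogeneous structure in a finite relational language.
\end{theorem}

The theorem applies, for instance, to every $\omega$-categorical coloured linear order or tree. By a result of Braunfeld and Laskowski~\cite{bl}, it also covers the entire range of exponential growth.

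\begin{corollary}
\label{cor-main}
Let $G$ be a closed permutation group on a countably infinite set, with $f_n\le C^n$ for some constant $C$. Then $G$ has finitely many closed supergroups, and $G$ is the automorphism group of a finitely bounded homogeneous structure. Up to conjugacy there are only countably many such groups.
\end{corollary}

We do not prove Thomas's conjecture in full, as many homogeneous structures are not monadically NIP.

Our starting point is the proof by Alecu, Ferguson, Kant\'e, Lozin, Vatter, and Zamaraev~\cite{letters} that a permutation class is geometrically griddable if its inversion graphs have bounded lettericity. That result also compares a structure (a permutation) with a reduct (its inversion graph). Its key observation is that an entry separating two entries with the same letter must be encoded between them~\cite[Proposition~6.1]{letters}. After boundedly many cuts, this forces two orders of different origin to agree. Here indiscernible sequences take the place of letters, and the same observation shows that two such sequences with six terms in common agree on a stretch between those terms. The number six does not depend on the arities of the relations involved, which is what allows us to handle all reducts at once without classifying them.

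Section~\ref{sec-defs} contains the definitions and the results we quote. We develop the separation argument in Section~\ref{sec-lines}, and use it in Section~\ref{sec-blocks} to cut a structure into definable pieces. Theorem~\ref{thm-main} is proved in Section~\ref{sec-proof}, and Section~\ref{sec-conclusion} discusses the limits of the method.

\section{Structures, Reducts, and Monadic NIP}
\label{sec-defs}

Our structures have a countably infinite domain $\Omega$, and tuples are finite. We write $x\equiv_C x'$ if the tuples $x$ and $x'$ have the same type over $C$. If they do not, we say that $C$ \emph{separates} them. We refer to Hodges~\cite{hodges} and Simon~\cite{simon:guide} for background.

A structure $N$ is \emph{$\omega$-categorical} if $\Aut(N)$ has finitely many orbits on $\Omega^n$ for each $n$. We use the following consequences of the Ryll-Nardzewski theorem freely. Over a finite set $C\subseteq\Omega$ there are finitely many types of $n$-tuples, and all are realized in $\Omega$. Their sets of realizations are the orbits of the pointwise stabilizer of $C$. A relation is definable over $C$ if and only if it is invariant under this stabilizer.

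A \emph{reduct} of $M$ is a structure on the same domain whose relations are definable in $M$ without parameters. Two structures are \emph{interdefinable} if each is a reduct of the other. For $\omega$-categorical structures, this means that they have the same automorphism group. A relational structure is \emph{homogeneous} if every isomorphism between finite substructures extends to an automorphism. It is \emph{finitely bounded} if its language is finite and, up to isomorphism, there are finitely many minimal finite structures that do not embed in it.

A structure is \emph{NIP} if, for every formula, the family of sets defined by its instances has finite VC-dimension. It is \emph{monadically NIP} if every expansion of every model of its theory by unary predicates is NIP. Coloured linear orders and trees are standard examples (see~\cite{parigot,simon:guide}). Both $\omega$-categoricity and monadic NIP pass to reducts.

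A sequence of tuples is \emph{indiscernible over $C$} if all of its increasing subsequences of each finite length have the same type over $C$. It is \emph{totally indiscernible over $C$} if this remains true under every reordering. We omit $C$ when it is empty. Two sequences are \emph{mutually indiscernible} if each is indiscernible over the other.

\begin{theorem}[Braunfeld and Laskowski~{\cite[Theorem~1.1]{bl}}]
\label{thm-bl}
In every model of a monadically NIP theory, the following hold for indiscernible sequences of tuples indexed by linear orders without endpoints.
\begin{itemize}
\item[\textup{(D)}] If two sequences are mutually indiscernible and $b$ is a single element, then at least one of them is indiscernible over $b$.
\item[\textup{(T)}] If a sequence is indiscernible over each element of a set $C$, then it is indiscernible over $C$.
\end{itemize}
\end{theorem}

These properties are called dp-minimality and endless indiscernible triviality.\footnote{The restriction to orders without endpoints comes from the corrected version of~\cite{bl}.} Their connection with growth is as follows.

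\begin{theorem}[Braunfeld and Laskowski~{\cite[Theorem~1.2]{bl}}]
\label{thm-bl-growth}
If a relational structure has quantifier elimination and is not monadically NIP, then for some $k$ the number of isomorphism types of its $n$-element substructures is eventually at least $\lfloor n/k\rfloor!$.
\end{theorem}

In the next two sections, $N$ is $\omega$-categorical and monadically NIP, and $\U$ is a sufficiently saturated and homogeneous elementary extension of $N$. Every tuple of $\U$ has a copy in $\Omega$ over any finite subset of $\Omega$. Statements about definable sets and finitely many elements therefore pass between $\U$ and $N$, and we use the same name for a definable set in both.

\section{Lines and Separation}
\label{sec-lines}

A \emph{line} is an indiscernible sequence $I=(a_t)_{t\in\R}$ of distinct elements of $\U$. It is \emph{symmetric} if it is totally indiscernible, and \emph{ordered} otherwise. We write $I|J$ for its restriction to an interval $J$. The real number $s$ is a \emph{position} of the element $b$ on $I$ if there is no open interval $J\ni s$ for which $I|J$ is indiscernible over $b$. For example, $a_s$ has position $s$.

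Our first result is a form of the description of indiscernibles in~\cite{bl}, which builds on Shelah~\cite{shelah}.

\begin{proposition}
\label{prop-position}
An element has at most one position on a line $I$. If no element of $C$ has a position in the interval $J$, then $I|J$ is indiscernible over $C$.
\end{proposition}
\begin{proof}
Restrictions of $I$ to disjoint open intervals are mutually indiscernible, so the first claim follows from (D). For the second, we may assume that $C$ is finite and then, by enlarging $J$, that $J$ is open.

Given $t_1<\cdots<t_n$ in $J$, choose disjoint open intervals $J_i\ni t_i$ such that $I|J_i$ is indiscernible over each element of $C$. By (T), $I|J_i$ is indiscernible over $C$ together with all terms indexed outside $J_i$. Changing one index at a time, we see that the type of $(a_{u_1},\dots,a_{u_n})$ over $C$ is constant on $J_1\times\cdots\times J_n$. This type is thus locally constant on the connected set of increasing $n$-tuples from $J$, so it is constant.
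\end{proof}

In particular, $b$ has no position on $I$ if and only if $I$ is indiscernible over $b$. We can now state our analogue of the separation principle of~\cite{letters}.

\begin{proposition}
\label{prop-separate}
If $s<t$ and $C$ separates $a_s$ from $a_t$, then some element of $C$ has a position in $[s,t]$. If the line is symmetric, then some element of $C$ has position $s$ or $t$.
\end{proposition}
\begin{proof}
The first claim is immediate from Proposition~\ref{prop-position}. Suppose that the second fails, and take a formula over $C$ that holds for $a_s$ but not for $a_t$. By Proposition~\ref{prop-position}, applied to its finitely many parameters, it holds for all $a_u$ with $u$ near $s$ and fails for all $a_u$ with $u$ near $t$. By total indiscernibility, its instances shatter every finite set of terms, contradicting NIP.
\end{proof}

If $a$ is a term of a symmetric line $I$, its \emph{fibre} $F_I(a)$ is the set of elements whose position is the index of $a$. Fibres of different terms are disjoint.

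\begin{observation}
\label{obs-symmetric}
Let $I$ be a symmetric line.
\begin{itemize}
\item[\textup{(a)}] For finite $C$, the terms whose fibres miss $C$ are totally indiscernible over $C$.
\item[\textup{(b)}] If $b\in F_I(a)$, there is an $\ell$ such that, for every term $a'\ne a$, the element $b$ together with any $\ell$ terms other than $a$ and $a'$ separates $a$ from $a'$.
\end{itemize}
\end{observation}
\begin{proof}
For (a), replace terms one at a time using Proposition~\ref{prop-separate}. For (b), let $y$ be a tuple of $\ell$ distinct terms other than $a$ and $a'$. By (a) with $C=\{a,b\}$, the types of $(a,y)$ and $(a',y)$ over $b$ depend only on $\ell$. If they were equal for every $\ell$, then $I$ would be indiscernible over $b$.
\end{proof}

Thus $b\in F_I(a)$ precisely when $I\setminus\{a\}$ is totally indiscernible over $b$ but $I$ is not. Consequently, fibres do not depend on how $I$ is indexed. It also follows that an element of $F_I(a)$ has a position on every line that consists of terms of $I$ and includes $a$.

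We now begin to compare two lines.

\begin{proposition}
\label{prop-nest}
Let $I=(a_t)$ and $K$ be lines, and let $p\le q$. Suppose that every term of $K$ has a position on $I$ in $[p,q]$, and that $K$ is indiscernible over $a_u$ and over $a_v$ for some $u<p$ and $v>q$. Then every element with a position on $K$ has a position on $I$ in $[p,q]$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop-position}, both $I|(-\infty,p)$ and $I|(q,\infty)$ are indiscernible over $K$. The hypothesis on $a_u$ and $a_v$ therefore shows that $K$ is indiscernible over every $a_t$ with $t\notin[p,q]$. By (T), $K$ is mutually indiscernible with each of these two restrictions.

Suppose that $b$ has a position on $K$ but no position on $I$ in $[p,q]$. Then $I|J$ is indiscernible over $b$ for some open interval $J\supseteq[p,q]$. Choose an increasing bijection $h$ of $J$ with $h(p)>q$, and an automorphism of $\U$ that fixes $b$ and sends $a_t$ to $a_{h(t)}$ for all $t\in J$. Let $K'$ be the image of $K$. Its terms have positions on $I$ in $[h(p),h(q)]$, and $b$ has a position on $K'$.

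Cut $J$ at a point of $(q,h(p))$ into open intervals $J^-<J^+$. Then $K$ and $I|J^+$ are mutually indiscernible, as are $K'$ and $I|J^-$. Every term of $K'$ has a position in $J^+$, so by (D), $K$ is indiscernible over that term. In the same way, $K'$ is indiscernible over every term of $K$. By (T), $K$ and $K'$ are mutually indiscernible. Neither is indiscernible over $b$, and this contradicts (D).
\end{proof}

The next two results play the role of the compatibility of reading orders in~\cite[Proposition~6.6]{letters}. Compatibility of definable orders is also central to Simon's work~\cite{simon:few,simon:rank}.

\begin{proposition}
\label{prop-ordered}
Let $I=(a_t)$ and $I'=(a'_t)$ be ordered lines with $a_t=a'_t$ for $t=-2,-1,0,1,2,3$. Then for every $v\in[0,1]$, the term $a'_v$ has a position on $I$ in $[0,1]$.
\end{proposition}
\begin{proof}
Since $I'$ is ordered, some increasing tuple of its terms changes type when two adjacent entries are transposed. Hence there is an $\ell$ with the following property: for $u<w$, the terms $a'_u$ and $a'_w$ are separated by any set consisting of $\ell$ terms of $I'$ before $a'_u$, one term between the two, and $\ell$ terms after $a'_w$.

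Call a term of $I'$ \emph{inner} if it has a position on $I$ in $[0,1]$. Suppose that all but finitely many $a'_t$ with $t>1$ were inner. Choosing $\ell$ inner terms indexed in $(1,2)$, one in $(2,3)$, and $\ell$ in $(3,\infty)$, we would separate $a_2$ from $a_3$, contrary to Proposition~\ref{prop-separate}. So infinitely many $a'_t$ with $t>1$ are not inner. Using $a_{-2}$ and $a_{-1}$, the same is true for $t<0$.

Now let $0<v<1$. The term $a'_v$, together with $\ell$ non-inner terms from each side, separates $a_0$ from $a_1$. By Proposition~\ref{prop-separate}, $a'_v$ is inner. The cases $v=0,1$ are trivial.
\end{proof}

\begin{proposition}
\label{prop-symmetric}
If symmetric lines $I$ and $I'$ share four terms $a,c_1,c_2,c_3$, then $F_I(a)=F_{I'}(a)$. Consequently this fibre is definable over $(a,c_1,c_2,c_3)$.
\end{proposition}
\begin{proof}
Suppose that $b\in F_{I'}(a)\setminus F_I(a)$. We may assume that $b$ lies in neither $F_I(c_1)$ nor $F_I(c_2)$. Let $j\in\{1,2\}$. By Observation~\ref{obs-symmetric}(b), $b$ together with any $\ell$ further terms of $I'$ separates $a$ from $c_j$. By Proposition~\ref{prop-separate}, all but finitely many terms of $I'$ therefore lie in $F_I(a)\cup F_I(c_j)$. As this holds for both values of $j$, all but finitely many lie in $F_I(a)$.

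Arrange the terms of $I'$ that lie in $F_I(a)$ into a line $K$. It includes $a$, so $b$ has a position on it. It includes neither $c_1$ nor $c_2$, so it is indiscernible over each of them. Index $I$ so that $a$ lies between $c_1$ and $c_2$. Proposition~\ref{prop-nest}, with $p=q$, now gives $b\in F_I(a)$, a contradiction. The reverse inclusion follows by symmetry. Finally, the fibre is invariant under the automorphisms fixing the four terms, so it is definable over them.
\end{proof}

\section{Blocks and Stars}
\label{sec-blocks}

A \emph{block} is a set $B$ together with a tuple $d$ of at most six \emph{parameters}, such that $B$ is definable over $d$ and the following holds: if a line lies in $B$ and is indiscernible over $d$, then every element with a position on that line lies in $B$. The whole domain is a block with no parameters. A block $(B',d')$ is a \emph{sub-block} of $(B,d)$ if $B'$ and the entries of $d'$ lie in $B\setminus d$. This relation is transitive.

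When $d$ lies in $\Omega$, we let $R(B)$ denote the group of automorphisms of $N$ that fix $d$ and every element of $\Omega\setminus B$. This group is normalized by the stabilizer of $d$ in $\Aut(N)$, and $R(B')\le R(B)$ whenever $B'$ is a sub-block of $B$. The point of the definition is that $R(B)$ is large.

\begin{proposition}
\label{prop-orbits}
Let $(B,d)$ be a block of $N$. For every $n$ there is a finite set $Y\subseteq\Omega\setminus B$ such that $n$-tuples from $B$ with the same type over $Y\cup d$ lie in the same orbit of $R(B)$. In particular, $R(B)$ has finitely many orbits on $B^n$.
\end{proposition}
\begin{proof}
We first note a symmetry. Let $(u_t,w_t)_{t\in\R}$ be an indiscernible sequence of pairs of tuples. If $(u_t)$ is indiscernible over the set of all $w_t$, then $(w_t)$ is indiscernible over the set of all $u_t$. Indeed, when comparing two increasing tuples of $w$'s over finitely many $u$'s, we may first move the indices of the $u$'s to the left of all the other indices.

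For tuples from $B$, write $x\approx x'$ if they have the same type over $(\Omega\setminus B)\cup d$. Suppose that $\approx$ has infinitely many classes on $B^n$. Since there are finitely many types of pairs $(x,x')$ over $d$, any two inequivalent $n$-tuples are separated by $d$ together with a tuple from $\Omega\setminus B$ of one fixed length. Start with an infinite set of pairwise inequivalent tuples. Repeatedly choose two of them, $x_i$ and $x'_i$, and such a separating tuple $y_i$, and then pass to an infinite subset whose members have the same type over $dy_i$. By Ramsey's theorem and compactness, we obtain a sequence $(x_t,x'_t,y_t)_{t\in\R}$, indiscernible over $d$, with $x_t,x'_t$ in $B$, with $y_t$ outside $B$, and with
\[
x_t\not\equiv_{dy_t}x'_t
\qquad\text{and}\qquad
x_t\equiv_{dy_s}x'_t\quad\text{for }s<t.
\]

Put $u_t=(x_t,x'_t)$. The sequence $(u_t)$ is indiscernible over $d$ but not over $dy_0$. By (T), it is not indiscernible over some coordinate sequence $(y_t^j)$. By the symmetry above and (T), the sequence $(y^j_t)$ is not indiscernible over some coordinate sequence $(u^i_t)$. Applying both once more, $(u^i_t)$ is not indiscernible over some element $y^j_s$. In particular $(u^i_t)$ is not constant, so it is a line. It lies in $B$ and is indiscernible over $d$, yet $y^j_s\notin B$ has a position on it. This contradicts the definition of a block.

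Hence $\approx$ has finitely many classes on each $B^n$, and so it coincides there with $\equiv_{Y_n\cup d}$ for some finite $Y_n\subseteq\Omega\setminus B$. If $x\approx x'$ are $n$-tuples and $b\in B$, choose $b'$ with $xb\equiv_{Y_{n+1}\cup d}x'b'$. Then $b'\in B$ and $xb\approx x'b'$. A back-and-forth argument now produces an element of $R(B)$ sending $x$ to $x'$.
\end{proof}

Each kind of line supplies blocks. Given an ordered line $I=(a_t)$, its \emph{segment} is the set of elements that have a position in $[0,1]$ on \emph{every} ordered line agreeing with $I$ at the indices $-2,\dots,3$.

\begin{proposition}
\label{prop-segment}
The segment of $I$ is a block with parameters $(a_{-2},\dots,a_3)$, and it contains $a_v$ for every $v\in[0,1]$.
\end{proposition}
\begin{proof}
The segment is invariant over the six parameters, so it is definable over them. It contains the stated terms by Proposition~\ref{prop-ordered}. It is a block by Proposition~\ref{prop-nest}, applied with $u=-1$ and $v=2$ to each of the lines in its definition.
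\end{proof}

Now let $c=(c_1,\dots,c_5)$ consist of five terms of a symmetric line, and let $S$ be the set of elements having the same type over $c$ as the remaining terms. Every $a\in S$ lies on a symmetric line through $c$. By Proposition~\ref{prop-symmetric}, the fibres of $a$ and of the $c_i$ do not depend on the choice of that line, so we denote them by $F(a)$ and $F(c_i)$. Note that $F(a)$ is disjoint from each $F(c_i)$. We call the family $\{F(a):a\in S\}$ a \emph{star} with \emph{base} $c$. It has infinitely many members, which are permuted by the automorphisms fixing $c$. Stars resemble one level of the tree decompositions of monadically stable structures~\cite{bs,lachlan}.

\begin{proposition}
\label{prop-star}
Any two fibres of a star are equal or disjoint. If $a,a'\in S$ have different fibres and the finite set $Z$ misses both, then $a\equiv_Z a'$.
\end{proposition}
\begin{proof}
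Let $c^-=(c_2,\dots,c_5)$, and let $S^-\supseteq S$ be the set of elements with the type of $c_1$ over $c^-$. Using symmetric lines through $c^-$, the fibre $F(a)$ is well-defined for every $a\in S^-$. We claim that
\begin{equation}
\label{eq-disjoint}
\text{if $a,a'\in S^-$ and $a'\notin F(a)$, then $F(a)\cap F(a')=\emptyset$.}
\end{equation}
Indeed, $\{a',c_3,c_4,c_5\}$ misses $F(a)$ and $F(c_2)$. By Proposition~\ref{prop-separate}, some automorphism fixes these four elements and sends $a$ to $c_2$. By Proposition~\ref{prop-symmetric}, it preserves $F(a')$ and sends $F(a)$ to $F(c_2)$, which is disjoint from $F(a')$.

Suppose that $a,a'\in S$ have intersecting fibres, so that $a'\in F(a)$, and suppose that $b\in F(a')\setminus F(a)$. Since $b$ and $c^-$ miss $F(a)$ and $F(c_1)$, some automorphism fixes $b$ and $c^-$ and sends $a$ to $c_1$. The image $a''$ of $a'$ lies in $S^-\cap F(c_1)$, and $b\in F(a'')$. Thus $F(a'')$ meets $F(a')$, and \eqref{eq-disjoint} gives $a''\in F(a')$. This is impossible because $F(a')$ and $F(c_1)$ are disjoint. Hence $F(a')\subseteq F(a)$, and equality follows by symmetry.

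Finally, suppose that the two fibres differ. Then $a$ and $c^-$ miss $F(a')$ and $F(c_1)$, so some automorphism fixes $a$ and $c^-$ and sends $c_1$ to $a'$. It takes a symmetric line through $a$ and $c$ to a symmetric line through $a$, $a'$, and $c^-$. Proposition~\ref{prop-separate}, applied to this line, gives $a\equiv_Z a'$.
\end{proof}

A fibre of a star is therefore definable over $c$ together with \emph{any} one of its elements. By Proposition~\ref{prop-nest}, it is a block with these six parameters.

Suppose that the nonempty tuples $x$ and $x'$ lie in different fibres of a star, each within a single fibre. We call them \emph{interchangeable} if $x\equiv_Z x'$ for every finite set $Z$ missing both fibres. This relation is invariant over the base.

\begin{proposition}
\label{prop-interchange}
Consider a star whose base $c$ lies in $\Omega$.
\begin{itemize}
\item[\textup{(a)}] For every $n$ there is a $q$ such that, among any $q$ tuples of length $n$ lying in $q$ different fibres, two are interchangeable.
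\item[\textup{(b)}] If $x$ and $x'$ are both interchangeable with $x''$, then $x\equiv_Z x'$ for every finite set $Z$ that misses the fibres of $x$ and $x'$.
\end{itemize}
\end{proposition}
\begin{proof}
For (a), give each fibre $F(a)$ the parameters $(a,c)$. Fix $a_0\in S$, and let $Y$ be the set provided by Proposition~\ref{prop-orbits} for $F(a_0)$. By Proposition~\ref{prop-star}, the same $Y$ works for every other fibre that misses $Y$. If $q$ is large enough, then two of our tuples, say $x$ in $F(a)$ and $x'$ in $F(a')$, lie in such fibres and satisfy $(a,x)\equiv_{Y\cup c}(a',x')$. Let $Z$ miss both fibres, and choose an automorphism $\sigma$ that fixes $Z\cup Y\cup c$ and sends $a$ to $a'$. Then $\sigma x$ and $x'$ have the same type over $Y\cup c\cup\{a'\}$, so they lie in the same orbit of $R(F(a'))$. Therefore $x\equiv_Z\sigma x\equiv_Z x'$.

For (b), let $F''$ be the fibre of $x''$. By Proposition~\ref{prop-star}, some automorphism fixes $c$, $x$, $x'$, and $Z\setminus F''$, and moves $F''$ to a fibre containing none of $x,x',x''$. The image $Z'$ of $Z$ misses the fibres of all three tuples, so $x\equiv_{Z'}x''\equiv_{Z'}x'$. Applying the inverse automorphism gives $x\equiv_Z x'$.
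\end{proof}

\section{Proof of the Main Result}
\label{sec-proof}

Fix an $\omega$-categorical monadically NIP structure $M$, and let $N$ be any reduct of it. Types, lines, blocks, and stars refer to $N$ unless we say otherwise. We call a number \emph{bounded} if it has an upper bound that depends only on $M$ and on any integers named in the statement at hand. In particular, the bound may not depend on $N$.

Our goal is to show that the type of a tuple is determined by the types of its subtuples of bounded length. To this end we find, in every large finite set, an element whose type over the rest of the set is controlled by boundedly many of the others. We look for it by repeatedly splitting the set into blocks. Either we meet a star with many sparsely occupied fibres, two of which must be interchangeable, or we obtain a long chain of nested blocks. Each outcome provides the element we need.

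\subsection{Uniform bounds}

Every relation definable in $N$ is definable in $M$ over the same parameters. This is all that is needed to make our earlier finiteness statements uniform.

\begin{proposition}
\label{prop-uniform}
The following hold.
\begin{itemize}
\item[\textup{(a)}] For every $m$ there is a bounded $m'$ with this property. Given a tuple $d$ of length at most six and a list of $m'$ distinct tuples of a common length at most six, some $m$ of them, in their given order, are terms of an $\R$-indexed sequence that is indiscernible over $d$ in an elementary extension of $M$.
\item[\textup{(b)}] The family of subsets of $\Omega$ definable with at most twelve parameters has bounded VC-dimension.
\item[\textup{(c)}] For every $n$, the number of orbits of $R(B)$ on $B^n$ is bounded over all blocks $B$.
\item[\textup{(d)}] For every $n$, the number $q$ in Proposition~\ref{prop-interchange}(a) may be chosen to be bounded over all stars.
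\end{itemize}
\end{proposition}
\begin{proof}
Whether $m$ tuples extend to a sequence as in (a) depends only on their joint type with $d$ in $M$, and so is expressed by a formula. If (a) failed, then compactness and Ramsey's theorem would give a tuple $d$ and an $\R$-indexed sequence, indiscernible over $d$, no $m$ of whose terms satisfy this formula. That is absurd. Part (b) holds because $M$ is NIP and has only finitely many inequivalent formulas in thirteen variables.

For the other two parts, note that up to the action of $\Aut(M)$ there are only finitely many relations of a given arity that are definable in $M$ with at most six parameters. In (c), we are counting the classes of one such equivalence relation, and this number is finite by Proposition~\ref{prop-orbits}. In (d), we need the clique number of one such graph, namely the graph joining two $n$-tuples if they lie in different fibres and are not interchangeable. This is finite by Proposition~\ref{prop-interchange}(a). In each case only finitely many values occur.
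\end{proof}

The sequence in (a) is also indiscernible in the sense of $N$. By reparametrizing $\R$, we may assign any increasing indices we like to the $m$ chosen terms.

\subsection{Splitting a block}

Proposition~\ref{prop-uniform}(a) gives blocks that split a small sample of a finite set, but we need them to split the set itself. The following finite version of an argument of Hrushovski, Pillay, and Simon~\cite{hps} bridges the gap.

\begin{proposition}
\label{prop-sample}
For all $v$ and $m$ there is an $\varepsilon>0$ such that the following holds. Let $X$ be a finite set with $|X|\ge m^2$, and let $\mathcal{S}$ be a family of subsets of $X$ of VC-dimension at most $v$, each of size less than $\varepsilon|X|$. Then $X$ has $m$ distinct elements, no $v+1$ of which lie in a common member of $\mathcal{S}$.
\end{proposition}
\begin{proof}
Let $n$ be large and put $\varepsilon=1/(2n)$. Let $\delta$ be the probability that $v+1$ independent uniform elements of $X$ lie in a common member of $\mathcal{S}$. Choose $x_1,\dots,x_n$ independently and uniformly. For each set $J$ of $v+1$ indices, the probability that some member of $\mathcal{S}$ contains $x_j$ precisely for $j\in J$ is at least $\delta(1-\varepsilon)^n\ge\delta/2$. By the Sauer--Shelah lemma, at most $(n+1)^v$ sets of indices are cut out by $\mathcal{S}$. Taking expectations,
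\[
\frac{\delta}{2}\binom{n}{v+1}\le (n+1)^v.
\]
We may therefore choose $n$, depending only on $v$ and $m$, so that $\delta\binom{m}{v+1}<1/2$. The probability of a repetition among $m$ random elements is also less than $1/2$, and the result follows.
\end{proof}

Our next result is similar in spirit to the separator lemma of Duron, M\"ahlmann, and Toru\'nczyk~\cite{dmt} for graph classes.

\begin{proposition}
\label{prop-split}
There are $\varepsilon>0$ and $n_1$, depending only on $M$, such that the following holds. If the block $(B,d)$ contains exactly $n\ge n_1$ elements of the finite set $X\subseteq\Omega$, then either
\begin{itemize}
\item[\textup{(a)}] $B$ has two disjoint sub-blocks, each with six parameters from $X$ and at least $\varepsilon n$ elements of $X$, or
\item[\textup{(b)}] there is a star with base in $X\cap(B\setminus d)$ such that, if $W$ is the union of those of its fibres that lie in $B\setminus d$, then $|X\cap(W\setminus F)|\ge\varepsilon n$ for every fibre $F$.
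\end{itemize}
\end{proposition}
\begin{proof}
Let $v$ be the bound in Proposition~\ref{prop-uniform}(b) and put $k=v+1$. Call a set \emph{light} if it is definable with at most twelve parameters and contains fewer than $\varepsilon n$ elements of $X\cap B$. For suitable $\varepsilon$ and $n_1$, Propositions~\ref{prop-sample} and~\ref{prop-uniform}(a) give $2k+12$ elements of $X\cap B$ that are terms of a line $I$ indiscernible over $d$, and no $k$ of which lie in a light set. This line lies in $B$, so every element with a position on it lies in $B\setminus d$.

Suppose that $I$ is ordered. Give the first $k+6$ chosen terms the indices $-2,\dots,3$ and $k$ indices in $(0,1)$, and give the others the same indices shifted by $6$. The segments of $(a_t)$ and $(a_{t+6})$ are sub-blocks of $B$. They are disjoint, since their elements have positions on $I$ in $[0,1]$ and $[6,7]$, respectively. By Proposition~\ref{prop-segment}, each contains $k$ of the chosen terms and so is not light. Thus (a) holds.

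If $I$ is symmetric, use five of the chosen terms as the base of a star. The others lie in different fibres, all contained in $B\setminus d$. For every fibre $F$, the set $W\setminus F$ therefore contains at least $k$ of them. It is definable over $d$, the base, and one element of $F$. Since it is not light, (b) holds.
\end{proof}

\subsection{Pockets}

Let $X\subseteq\Omega$ be finite. Consider an element $b\in X$, a set $Y\subseteq X\setminus\{b\}$, and a set $D(b)$ definable over $Y\cup\{b\}$. For $b'\equiv_Y b$, write $D(b')$ for the set defined by the same formula with $b'$ in place of $b$. We call $(b,Y,D)$ a \emph{pocket} of $X$ if
\begin{itemize}
\item[(P1)] $X\cap D(b)\subseteq Y\cup\{b\}$,
\item[(P2)] whenever $b'\equiv_Y b$ and the finite set $U$ misses $D(b)\cup D(b')$, we have $b'\equiv_{Y\cup U}b$, and
\item[(P3)] either the sets $D(b')$ are all equal, or infinitely many of them are pairwise disjoint.
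\end{itemize}
The \emph{size} of the pocket is $|Y|$, and two pockets are \emph{disjoint} if their sets $D(b)$ are. For example, in $(\Q,<)$ we may take $Y$ to consist of the two neighbours of $b$ in $X$, and $D(b)$ to be the interval between them. In a set with no structure, we may take $Y=\emptyset$ and $D(b)=\{b\}$.

\begin{proposition}
\label{prop-dichotomy}
For every $z\ge1$ there is an integer $z^*>z$, depending only on $z$ and $M$, such that the following holds. If a block contains more than $z^*$ elements of $X$, then either $X$ has two disjoint pockets of size at most $2z+5$, or the block has two disjoint sub-blocks, each with six parameters from $X$ and more than $z$ elements of $X$.
\end{proposition}
\begin{proof}
Call a fibre \emph{sparse} if it contains between $1$ and $z$ elements of $X$. By Proposition~\ref{prop-uniform}(d), there is a bounded $q\ge1$ such that every star with $q$ sparse fibres has two, $F$ and $F''$, for which enumerations $x$ of $X\cap F$ and $x''$ of $X\cap F''$ are interchangeable. Choose $z^*>\max(z,n_1,zq/\varepsilon)$ and apply Proposition~\ref{prop-split}.

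In case (a) we are done, so consider the star of case (b), and let $c$ be its base. If it has fewer than $q$ sparse fibres, then these contain fewer than $\varepsilon z^*$ elements of $X$ in total. At least two of the fibres in $W$ must then contain more than $z$ elements of $X$. Each of these is a sub-block, with $c$ and one of those elements as parameters.

Otherwise we have $F$, $F''$, $x$, and $x''$ as above. Let $b$ be an entry of $x$. Let $Y$ consist of $c$, $x''$, and the other entries of $x$, and let $D(b)=F$, the fibre containing $b$. Then (P1) is clear. If $b'\equiv_Y b$, then replacing $b$ by $b'$ turns $x$ into a tuple $x'$ that lies in the fibre $D(b')$ and is interchangeable with $x''$. Proposition~\ref{prop-interchange}(b), with $Z=U\cup c\cup x''$, gives (P2). If $x$ has another entry, then $D(b')=F$ for every $b'$. If it does not, then by Proposition~\ref{prop-star} every fibre other than $F''$ occurs as some $D(b')$. Thus (P3) holds. Exchanging the roles of $x$ and $x''$ gives a second pocket, disjoint from the first.
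\end{proof}

We now show that the second alternative, when repeated, also produces pockets.

\begin{proposition}
\label{prop-pockets}
There is an integer $r$, depending only on $M$, such that every finite set $X\subseteq\Omega$ with more than $r$ elements has two disjoint pockets of size at most $r$.
\end{proposition}
\begin{proof}
We begin by choosing constants. By Proposition~\ref{prop-uniform}(a) and the pigeonhole principle, there is an $L$ with the following property. In any list of $L+1$ blocks with distinct parameter tuples of length six, some three are defined by the same formula of $M$ and have parameter tuples that, in order, are terms of a sequence indiscernible in the sense of $M$.

Put $z_0=6$. Given $z_l$, use Proposition~\ref{prop-uniform}(c) to bound the number of orbits of any $R(B)$ on tuples from $B$ of length at most $z_l^*$, and let $t_l$ be $z_l^*$ times this bound. Obtain $z_{l+1}$ from $z_l$ by applying the operation $z\mapsto z^*$ a total of $t_l$ times. Finally, put $r=2z_L^*+18$.

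Suppose that $|X|>r$ but that $X$ does not have the required pockets. Then the second alternative of Proposition~\ref{prop-dichotomy} holds whenever we apply it with $z\le z_L$. In particular, $\Omega$ has two disjoint sub-blocks with more than $z_L$ elements of $X$ each. Let $B_L$ be either one. We obtain a contradiction by finding a pocket of size at most $r$ with $D(b)\subseteq B_L$.

\medskip\noindent\emph{A chain of blocks.}
We construct $B_{L-1},\dots,B_0$ so that $B_l$ is a sub-block of $B_{l+1}$ with six parameters from $X$, so that $z_l<|X\cap B_l|\le z_l^*$, and so that
\begin{equation}
\label{eq-copy}
\text{every tuple of distinct elements of $X\cap B_l$ has an image under $R(B_{l+1})$ in $X\setminus B_l$.}
\end{equation}
Given $B_{l+1}$, consider the tuples from $X\cap B_{l+1}$ of length at most $z_l^*$. Choose one of them from each orbit of $R(B_{l+1})$ that contains one, and let $T$ be the set of all their entries. Then $|T|\le t_l$. Repeated use of Proposition~\ref{prop-dichotomy} gives $2^{t_l}$ pairwise disjoint sub-blocks of $B_{l+1}$, each with more than $z_l$ elements of $X$. One of them misses $T$. As long as it has more than $z_l^*$ elements of $X$, Proposition~\ref{prop-dichotomy} lets us replace it by a sub-block with fewer, but still more than $z_l$. The process ends at a suitable $B_l$. Let $d_l$ denote the parameter tuple of $B_l$, and note that these tuples are pairwise disjoint.

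\medskip\noindent\emph{Refining the chain.}
By the choice of $L$, there are $i<j<k$ such that $B_i,B_j,B_k$ are the members $C_0,C_1,C_2$ of a family $(C_t)_{t\in\R}$ defined by one formula of $M$ from an indiscernible sequence of parameters. These sets increase with $t$. As $X$ is finite, there are $0<u<v<1$ with
\[
X\cap C_u=X\cap C_v.
\]
By realizing their type in $M$ over $X$, we may take the parameters of $C_u$ and $C_v$ to lie in $\Omega$. Both sets are images of $B_i$ under $\Aut(M)\le\Aut(N)$, so both are blocks. By indiscernibility, each of $B_i,C_u,C_v,B_j,B_k$ is a sub-block of the next.

Some automorphism of $M$ takes the pair of blocks $(C_u,C_v)$, with their parameters, to $(C_u,B_k)$. Hence, for each $n$, the orbits of $R(C_v)$ and the orbits of $R(B_k)$ divide $C_u^n$ into the same finite number of parts. Since $R(C_v)\le R(B_k)$, the first partition refines the second, and so they are equal. That is,
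\begin{equation}
\label{eq-same}
\text{tuples from $C_u$ in the same orbit of $R(B_k)$ are in the same orbit of $R(C_v)$.}
\end{equation}

\medskip\noindent\emph{The pocket.}
Since $|X\cap B_i|>6$, we can choose $b\in X\cap B_i$ outside $d_i$. It also lies outside $d_j$ and $d_k$. Let $x$ enumerate $X\cap C_u$. As $C_u\subseteq B_{k-1}$, statement \eqref{eq-copy} gives a tuple $x''$ from $X\setminus B_{k-1}$ in the same orbit of $R(B_k)$ as $x$. Put
\[
Y=\bigl((X\cap B_j)\setminus\{b\}\bigr)\cup x''\cup d_i\cup d_j\cup d_k
\qquad\text{and}\qquad
D(b)=B_j.
\]
Then $|Y|\le 2z_j^*+18\le r$, and (P1) holds. So does (P3), because $B_j$ is definable over $Y$.

To verify (P2), let $\sigma\in\Aut(N)$ fix $Y$ and send $b$ to $b'$. Since $\sigma$ fixes $d_i$, we have $b'\in B_i\subseteq C_u$. The other entries of $x$ are fixed, so $\sigma x$ lies in $C_u$. Since $\sigma$ fixes $d_k$, it normalizes $R(B_k)$. As it also fixes $x''$, the tuple $\sigma x$ lies in the $R(B_k)$-orbit of $x''$, which is that of $x$. By \eqref{eq-same}, there is some $\rho\in R(C_v)$ with $\rho x=\sigma x$. This $\rho$ sends $b$ to $b'$ and fixes the other entries of $x$. It also fixes everything outside $C_v$, which includes the rest of $X$ and every set $U$ missing $B_j$. Therefore $b'\equiv_{Y\cup U}b$, as required.
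\end{proof}

\subsection{From finite sets to all reducts}

We can now prove Theorem~\ref{thm-main}. Let $r$ be as in Proposition~\ref{prop-pockets}, and let $N^\sharp$ be the structure on $\Omega$ with one relation for each orbit of $\Aut(N)$ on tuples of length at most $r+2$. Its language is finite.

\begin{proposition}
\label{prop-homogeneous}
The structure $N^\sharp$ is homogeneous, and $\Aut(N^\sharp)=\Aut(N)$.
\end{proposition}
\begin{proof}
It suffices to show that every embedding $f$ of a finite substructure $X$ of $N^\sharp$ into $N^\sharp$ extends to an automorphism of $N$. We use induction on $|X|$. For $|X|\le r+2$ this holds by definition. Otherwise, take a pocket $(b,Y,D)$ of $X$ of size at most $r$, and let $U=X\setminus(Y\cup\{b\})$.

By induction, we may assume that $f$ fixes $X\setminus\{b\}$. Put $b'=f(b)$. For each $u\in U$, the set $Y\cup\{b,u\}$ has at most $r+2$ elements, so $b'\equiv_{Y\cup\{u\}}b$. By (P1) we have $u\notin D(b)$, and hence $u\notin D(b')$. Now (P2) gives $b'\equiv_{Y\cup U}b$, which completes the induction.
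\end{proof}

Every relation of $N^\sharp$ is a union of orbits of $\Aut(M)$ on tuples of length at most $r+2$. There are finitely many such unions, and $r$ does not depend on $N$. Therefore $M$ has only finitely many reducts up to interdefinability. One claim of Theorem~\ref{thm-main} remains, and it is the reason we asked for two pockets.

\begin{proposition}
\label{prop-bounded}
The structure $N^\sharp$ is finitely bounded.
\end{proposition}
\begin{proof}
Let $E$ be a finite structure in the language of $N^\sharp$ with more than $2r+3$ elements, all of whose proper substructures embed in $N^\sharp$. It suffices to show that $E$ embeds as well.

Choose $e\in E$ and identify $E\setminus\{e\}$ with a set $X\subseteq\Omega$. Take disjoint pockets $(b_1,Y_1,D_1)$ and $(b_2,Y_2,D_2)$ of $X$ of size at most $r$. The substructure on $Y_1\cup Y_2\cup\{b_1,b_2,e\}$ is proper, so by homogeneity it has an embedding that is the identity away from $e$. The image of $e$ lies outside $D_1(b_1)$ or outside $D_2(b_2)$. Let $(b,Y,D)$ be a pocket for which it lies outside, and put $U=E\setminus(Y\cup\{b\})$. We claim that for every $u\in U$,
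\begin{equation}
\label{eq-outside}
\text{every embedding $g$ of $Y\cup\{b,u\}$ that fixes $Y$ satisfies $g(u)\notin D(g(b))$.}
\end{equation}
By homogeneity it is enough to check one such embedding. We have just done so for $u=e$, and for the other elements of $U$ the identity works by (P1).

Now take an embedding $f$ of $E\setminus\{b\}$ that fixes $Y$. Let $V\subseteq U$ have at most $r+1$ elements. The substructure on $Y\cup V\cup\{b\}$ is proper, so by homogeneity the restriction of $f$ to $Y\cup V$ extends to it. Let $b_V$ be the image of $b$. Then $b_V\equiv_Y b$, and $D(b_V)$ misses $f(V)$ by \eqref{eq-outside}.

There is some $b^*\equiv_Y b$ for which $D(b^*)$ misses all of $f(U)$. Indeed, if the sets $D(b')$ are all equal, then any choice works by the previous paragraph. Otherwise, by (P3), infinitely many of them are pairwise disjoint, and one of these misses the finite set $f(U)$.

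Property (P2) is invariant under automorphisms fixing $Y$, so it applies to $b_V$ and $b^*$. It gives $b^*\equiv_{Y\cup f(V)}b_V$ for every $V$. Since all relations have arity at most $r+2$, setting $f(b)=b^*$ extends $f$ to an embedding of $E$.
\end{proof}

This completes the proof of Theorem~\ref{thm-main}. To deduce Corollary~\ref{cor-main}, let $M$ have one relation for each orbit of $G$ on tuples. Then $M$ is $\omega$-categorical, has quantifier elimination, and has automorphism group $G$. Its $n$-element substructures fall into $f_n$ isomorphism types, so $M$ is monadically NIP by Theorem~\ref{thm-bl-growth}. The closed supergroups of $G$ are the automorphism groups of the reducts of $M$, so Theorem~\ref{thm-main} gives the first two claims. The last follows because, by Fra\"iss\'e's theorem, a finitely bounded homogeneous structure is determined up to isomorphism by a finite list of finite structures.

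\section{Concluding Remarks}
\label{sec-conclusion}

We have shown that a single bound on arity serves for all reducts of an $\omega$-categorical monadically NIP structure. The bound comes from compactness and repeated use of Ramsey's theorem, and we have not attempted to estimate it. It would be interesting to know whether the number of reducts can be bounded in terms of the constant $C$ of Corollary~\ref{cor-main} alone.

Some hypothesis beyond $\omega$-categoricity is necessary, since the countable atomless Boolean algebra has infinitely many reducts~\cite{bcs}. A natural next case of Thomas's conjecture is that of NIP structures. There an element may have several positions on a line, as already happens for a generic pair of linear orders, so Proposition~\ref{prop-position} fails. The last step of our proof does not use monadic NIP, however. It applies to any $\omega$-categorical structure whose reducts satisfy the conclusion of Proposition~\ref{prop-pockets}.

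\end{document}
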